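\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{remark}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rR}{\mathrm{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perv}{Perv}

\begin{document}

\begin{center}
{\LARGE\bf Constructible Sheaves on Arithmetic Schemes}
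\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On a separated scheme of finite type over $\Z[1/\ell]$, the triangulated
category of constructible $\ell$-adic complexes is shown to be the bounded
derived category of constructible sheaves, and also that of perverse sheaves.
Higher direct images are shown to be effaceable in every characteristic, mixed
characteristic included. The arithmetic input is that every finitely ramified
$\ell$-adic representation of a number field satisfies the weak Leopoldt
conjecture over some false Tate curve extension.
\end{abstract}

\section*{Introduction}

A theorem of Beilinson \cite{Be} recovers the constructible derived category of
an algebraic variety from its perverse sheaves. Nori \cite{No} proved, for
complex varieties, that ordinary constructible sheaves will do as well, and
hoped that this would be of use for motivic sheaves. Barrett \cite{Ba} extended
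Nori's theorem to algebraically closed fields of positive characteristic.
Tubach \cite{Tu} carried it over to Nori motives and mixed Hodge modules.

The $\ell$-adic realisation of a motivic sheaf, however, lives on a scheme of
finite type over $\Z$. There the cohomology contains Tate--Shafarevich groups,
about which little is known, and sheaves may ramify wildly along the closed
fibres. We prove that both theorems nevertheless hold on such schemes.

Fix a prime $\ell$ and a finite extension $E$ of $\Q_\ell$, with ring of
integers $\cO$. We write $D(X)$ for $D^b_c(X,E)$, and $C(X)$ and $\Perv(X)$ for
its subcategories of constructible and of perverse sheaves. An \emph{arithmetic
scheme} is a separated scheme of finite type over $\Z[1/\ell]$. Its perverse
t-structure is the one attached to the function
$x\mapsto\dim\overline{\{x\}}$, as in \cite[\S2.2]{Mo}.

\begin{theorem}
For every arithmetic scheme $X$, the realisation functors
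\[
D^b(C(X))\longrightarrow D(X)\longleftarrow D^b(\Perv(X))
\]
are equivalences.
\end{theorem}

An additive functor $T$ on $C(X)$ is called \emph{effaceable} if each $G$
admits a monomorphism $G\to G'$ in $C(X)$ that $T$ sends to zero. The first
equivalence comes from the following statement.

\begin{theorem}
Let $X$ be an arithmetic scheme, $F\in C(X)$ and $q>0$. Then
$G\mapsto\Hom_{D(X)}(F,G[q])$ is effaceable. In particular $\rH^q(X,\cdot)$ is
effaceable.
\end{theorem}

The relative version needs no arithmetic, and holds over more general bases.

\begin{theorem}
Let $S$ be the spectrum of a field or of an excellent Dedekind domain in which
$\ell$ is invertible. Let $f:X\to Y$ be a morphism of separated $S$-schemes of
finite type, and let $F\in C(X)$. Then $\rR^qf_*$ and
$\mathbf{Ext}^q(F,\cdot)$ are effaceable on $C(X)$ for all $q>0$.
\end{theorem}

With finite coefficients one effaces cohomology by passing to finite covers.
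With coefficients in $E$ this achieves nothing, because of the trace. Already
for an open subscheme $U$ of the spectrum of a ring of integers, one has to
construct finite dimensional Galois representations that kill $\rH^2(U,V)$. The
obvious candidates are the unipotent cyclotomic thickenings of $V$. Their
$\rH^2$ vanishes in the limit exactly when $V$ satisfies the weak Leopoldt
conjecture over the cyclotomic extension, which is an open problem (see
\cite{PR}, and \cite{Ja} for Jannsen's closely related conjecture). We prove
that conjecture over a slightly larger extension.

Let $K$ be a number field and let $V$ be a continuous finite dimensional
$E$-representation of $\Gal(\overline K/K)$, unramified at almost all primes.
Let $T$ be a stable lattice. We assume $\mu_{2\ell}\subset K$; this costs
nothing, since the fields below contain $\mu_{2\ell}$ anyway. For a set $\Sigma$
of primes, $K_\Sigma$ is the maximal extension unramified outside $\Sigma$.

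\begin{theorem}
There is an $a\in K^\times$, not a root of unity, with the following property.
Put $K_\infty=K(\mu_{\ell^\infty},a^{1/\ell^\infty})$. Then
\[
\rH^2(\Gal(K_\Sigma/K_\infty),V/T)=0
\]
for every finite set $\Sigma$ outside which $V$ is unramified and $\ell$ and $a$
are units.
\end{theorem}

The cyclotomic conjecture follows for almost all twists of $V$ in this tower.

\begin{theorem}
With $a$ and $\Sigma$ as in Theorem~4,
\[
\rH^2\bigl(\Gal(K_\Sigma/K(\mu_{\ell^\infty})),(V/T)\otimes\psi\bigr)=0
\]
for all but finitely many characters $\psi$ of finite order of the group
$\Gal(K_\infty/K(\mu_{\ell^\infty}))\cong\Z_\ell$.
\end{theorem}

Nothing is assumed about the image of $V$ or its behaviour at $\ell$, and $V$
need not come from geometry. The vanishing in Theorem~4 is classical over
extensions that contain $\mu_{\ell^\infty}$ and trivialise $V$, by a theorem of
Iwasawa (see \cite[\S4]{Ve}). Over abelian extensions it is usually obtained from
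an Euler system, as in \cite{Ru} and \cite{Ka}. We do not prove the cyclotomic
conjecture for $V$ itself: the trivial character may be one of the exceptions in
Theorem~5.

That cup products with $a$ govern $\rH^2$ in a Kummer tower is an idea of
Sharifi \cite{Sh}, developed in \cite{LLSWW}. Auxiliary primes are a familiar
tool with finite coefficients, in Kolyvagin's method \cite{Ru} and in Schmidt's
work on rings of integers of type $K(\pi,1)$ \cite{Sc}. The new point here is
Lemma~\ref{pairing}. It applies Chebotarev's theorem to a Heisenberg group in
characteristic zero, and shows that these cup products are non-degenerate.

Theorems~4 and~5 are proved in the first section. The second section is
geometric and independent of the first. Nori's proof makes a polynomial monic
and extends lisse sheaves from a stratum to a neighbourhood, and neither step is
available over $\Z$. We keep his fibration by lines, but apply it to injective
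ind-objects at generic points, where no control of ramification is required.
Theorems~1--3 are deduced in the third section.

\section{The cohomology of Kummer towers}

\begin{notation}\label{kummer}
Let $a$ be a unit on a scheme on which $\ell$ is invertible. The compatible
systems of $\ell$-power roots of $a$ form a torsor $\mathcal T$ under
$\Z_\ell(1)$. Let $\cL_m=\cL_{m,a}$ be the lisse sheaf of $E$-valued polynomial
functions of degree at most $m$ on $\mathcal T$. Put $\cL_{-1}=0$ and
$\cL=\varinjlim\cL_m$. Then $\cL_0=E$, and the extension
\[
0\to E\to\cL_1\to E(-1)\to0
\]
is given, up to sign, by the Kummer class of $a$. Differentiating $m$ times
identifies $\cL_{m+1}/\cL_{m-1}$ with $\cL_1(-m)$. The cohomology of an ind-sheaf
such as $\cL$ always means the direct limit of the cohomology groups.
\end{notation}

In the rest of this section $K\supset\mu_{2\ell}$ is a number field, $U$ is a
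non-empty open subscheme of $\Spec\cO_K[1/\ell]$, and $V$ is a lisse $E$-sheaf on
$U$. Cohomology on $U$ agrees with the continuous cohomology of $\pi_1(U)$. We
write $h^q$ for $\dim\rH^q$. The following facts are standard (see
\cite[Ch.~I, \S\S4--5 and Ch.~II, \S\S2--3]{Mi} and \cite[Ch.~5]{Ne}).

\begin{enumerate}
\item[(A)] The group $\pi_1(U)$ has $\ell$-cohomological dimension at most $2$.
The $h^q(U,V)$ are finite, and Tate's Euler characteristic formula gives
$h^1(U,V)\geq h^2(U,V)$.
\item[(B)] The spaces $\rH^q_c(U,V^*)$ and $\rH^{3-q}(U,V(1))$ are dual,
compatibly with connecting homomorphisms and with shrinking $U$. The kernel of
$\rH^1_c(U,V^*)\to\rH^1(U,V^*)$ is a quotient of $\bigoplus\rH^0(K_v,V^*)$, where
$v$ runs over the finite primes outside $U$.
\item[(C)] If $U'\subset U$ is a non-empty open subscheme, and Frobenius does not
have the eigenvalue $1$ on $V$ at any point of $U-U'$, then
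$\rH^2(U,V(1))\to\rH^2(U',V(1))$ is bijective. This is the Gysin sequence.
\end{enumerate}

Let $\chi$ be the cyclotomic character, and let $\gamma$ generate
$\Gamma=\Gal(K(\mu_{\ell^\infty})/K)\cong\Z_\ell$. Put $\Lambda=\cO[[\Gamma]]$ and
$R=\Lambda[1/\ell]$; the latter is a principal ideal domain. The group
$\pi_1(U)$ acts on every $\Lambda$-module through $\Gamma$. For a stable lattice
$T\subset V$, the Iwasawa cohomology
\[
\bH(V)=\rH^2(U,T\otimes_{\cO}\Lambda)[1/\ell]
\]
is a finitely generated $R$-module. By (A) it is right exact in $V$, and
\begin{equation}\label{base}
\rH^2(U,V\otimes_EN)=\bH(V)\otimes_RN
\end{equation}
for every torsion $R$-module $N$. In particular
$\rH^2(U,V(n))=\bH(V)/\fp_n$, where $\fp_n=(\gamma-\chi(\gamma)^n)$.

Let $r(V)$ be the rank of $\bH(V)$. Then $h^2(U,V(n))\geq r(V)$ for all $n\in\Z$,
with equality for all but finitely many $n$. Hence $r(V)$ is unchanged by Tate
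twists and, in view of (C), by shrinking $U$.

\begin{prop}\label{rank}
Let $V_1,\dots,V_k$ be absolutely irreducible lisse sheaves on $U$. There is an
$a\in K^\times$, not a root of unity, such that
$r(V_i\otimes\cL_{1,a})=r(V_i)$ for all $i$.
\end{prop}

We draw the consequences first, and prove the proposition at the end of the
section. Put $N_\infty=R[(\gamma-1)^{-1}]/R$. This is a divisible torsion
$R$-module, and it contains the trivial representation $E$.

\begin{cor}\label{vanish}
Given $V$, there is an $a\in K^\times$, not a root of unity, such that the
following holds on every $U$ on which $V$ is lisse and $a$ is a unit:
\begin{enumerate}
\item[\rm(1)] $\rH^2(U,V\otimes N_\infty\otimes\cL)=0$,
\item[\rm(2)] $\rH^2(U,V(n)\otimes\cL)=0$ for all $n\ll0$.
\end{enumerate}
\end{cor}

\begin{proof}
Enlarge $E$ so that the constituents of $V$ are absolutely irreducible, and
choose $a$ for them by Proposition~\ref{rank}. Since $\rH^2$ is right exact, we
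may suppose that $V$ is one of these constituents. In the exact sequence
\[
\bH(V(j))\xrightarrow{\ u_j\ }\bH(V(j)\otimes\cL_1)\to\bH(V(j-1))\to0
\]
the last two modules have the same rank. So the image of $u_j$ is a finitely
generated torsion module. It follows that $u_j\otimes N_\infty=0$ for all $j$,
and that $u_0\otimes R/\fp_n=0$ for all but finitely many $n$.

Let $N$ be $N_\infty$, or $R/\fp_n$ with $n\ll0$, and put $W=V\otimes N$. By
\eqref{base}, the map
\[
\rH^2(U,W(-m))\to\rH^2(U,W\otimes\cL_1(-m))
\]
is zero for every $m\geq0$. This is the map induced by
$\cL_m/\cL_{m-1}\to\cL_{m+1}/\cL_{m-1}$. Therefore $\rH^2(U,W\otimes\cL_m)$ and
$\rH^2(U,W\otimes\cL_{m-1})$ have the same image in $\rH^2(U,W\otimes\cL)$. As
$\cL_{-1}=0$, all these images vanish.
\end{proof}

\begin{proof}[Proof of Theorem~4]
Take $a$ as in the corollary, let $U$ be the complement of $\Sigma$, and choose
$n$ as in (2). Put $A=(V/T)(n)$; over $K_\infty$ it is isomorphic to $V/T$. For a
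profinite set $Z$, write $\mathcal F(Z)$ for the group of locally constant
functions $Z\to A$.

Let $\cL^\circ_m\subset\cL_m$ be the lattice of $\cO$-valued polynomials. Mahler's
expansion in binomial coefficients shows that
$\mathcal F(\mathcal T)=\varinjlim A\otimes\cL_m^\circ$. By (A), the group
$\rH^2(U,A\otimes\cL^\circ_m)$ is a quotient of $\rH^2(U,V(n)\otimes\cL_m)$. Hence
$\rH^2(U,\mathcal F(\mathcal T))=0$.

Let $\pi_1(U)$ act diagonally on $\mathcal T\times\Gamma$. Translation by $\Gamma$
in the second factor commutes with this action, and gives an exact sequence
\[
0\to\mathcal F(\mathcal T)\to\mathcal F(\mathcal T\times\Gamma)
\xrightarrow{\gamma-1}\mathcal F(\mathcal T\times\Gamma)\to0.
\]
So the discrete $\ell$-primary $\Gamma$-module
$\rH^2(U,\mathcal F(\mathcal T\times\Gamma))$ has no invariants, and is therefore
zero. Any orbit of $\pi_1(U)$ in $\mathcal T\times\Gamma$ is a closed subset
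isomorphic to $\Gal(K_\infty/K)$. Restriction of functions to it is surjective,
so $\rH^2(U,\mathcal F(\Gal(K_\infty/K)))=0$ by (A). Shapiro's lemma finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~5]
Put $G=\Gal(K_\infty/K)$, and let $h$ generate its normal subgroup
$\Gal(K_\infty/K(\mu_{\ell^\infty}))$. Let $Y$ be the Pontryagin dual of
$\rH^1(\Gal(K_\Sigma/K_\infty),V/T)$. By inflation-restriction and Nakayama's
lemma, $Y$ is finitely generated over the Noetherian ring $\cO[[G]]$. So the
increasing chain of submodules $\ker(h^{\ell^m}-1\mid Y)$ is constant from some
$m_0$ on.

By Theorem~4 and the Hochschild--Serre spectral sequence, the dual of the group
in Theorem~5 is the eigenspace of $h$ in $Y\otimes_{\cO}\cO[\psi]$ for the
eigenvalue $\psi(h)$. That eigenspace is killed by $\psi(h)^{\ell^{m_0}}-1$. It is
also torsion free, because its dual is divisible by (A). It thus vanishes when
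$\psi$ has order greater than $\ell^{m_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rank}]
We are free to replace each $V_i$ by a Tate twist. All but finitely many twists
$V$ of $V_i$ have the following properties.
\begin{enumerate}
\item[(a)] The Zariski closure of the image of $\pi_1(U)$ in $GL(V)$ contains the
scalars, and the same is true for $V(-1)$.
\item[(b)] $\rH^0(K_v,V^*)=0$ for every finite prime $v\notin U$.
\item[(c)] $h^2(U,V)=h^2(U,V(1))=r(V)$.
\end{enumerate}
We have already seen (c), and (b) holds because $\chi$ has infinite order on each
decomposition group. For (a), consider the Zariski closure of $\pi_1(U)$ in
$GL(V_i)\times\mathbb G_m$, the second component being $\chi$. It is reductive, so
the centre of its identity component has a cocharacter $\nu$ with
$\langle\chi,\nu\rangle\neq0$. Adding up the conjugates of $\nu$, we make it
central in the whole group. By Schur's lemma $\nu(t)$ acts on $V_i$ as a scalar
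$t^e$. It then acts on $V_i(n)$ as $t^{e+n\langle\chi,\nu\rangle}$, which is
non-trivial for all $n$ with at most one exception.

Assume now that every $V_i$ satisfies (a)--(c). Let $\cP$ be the set of closed
points of $U$ whose Frobenius does not have the eigenvalue $1$ on any $V_i$ or
$V_i(-1)$. By (a), the function $\det(g-1)$ on one of these representations
cannot vanish on a whole coset of an open subgroup. Chebotarev's theorem
therefore shows that
\begin{equation}\label{dense}
\text{the Frobenius elements at points of $\cP$ are dense in $\pi_1(U)$.}
\end{equation}

Call an open $U'\subset U$ \emph{allowed} if $U-U'$ is a finite subset of $\cP$,
and let $\cA\subset K^\times$ be the union of the unit groups of the allowed
$U'$. Let $V$ be one of the $V_i$. By (C), cup product with the Kummer class of
$a\in\cA$ defines a map
\[
\delta_a:\rH^1(U,V)\to\rH^2(U',V(1))=\rH^2(U,V(1)),
\]
and $\delta_{aa'}=\delta_a+\delta_{a'}$. If $\delta_a$ is surjective, the sequence
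$0\to V(1)\to V(1)\otimes\cL_1\to V\to0$ gives, with (C) and (c),
\[
r(V\otimes\cL_1)\leq h^2(U',V(1)\otimes\cL_1)=h^2(U',V)=h^2(U,V)=r(V).
\]
The opposite inequality holds by right exactness. So we need an $a$ for which
$\delta_a$ is surjective for all the $V_i$.

Let $\mathcal M$ be the span over $\overline E$ of the maps $\delta_a$ for a given
$V$, and choose $m_0\in\mathcal M$ of maximal rank. Every $m\in\mathcal M$ maps
$\ker m_0$ into the image of $m_0$, since otherwise $m_0+tm$ would have larger
rank for general $t$. Suppose that $m_0$ is not surjective. By (A) and (c) we
have $h^1(U,V)\geq h^2(U,V(1))$, so $m_0$ is not injective either. Choose
$b\neq0$ in its kernel and a linear form $c\neq0$ vanishing on its image. Then
$c(\delta_ab)=0$ for all $a\in\cA$. After a finite extension of $E$, this
contradicts Lemma~\ref{pairing} below.

Thus, in the span of the tuples $(\delta_a)_{1\leq i\leq k}$, surjectivity of each
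component is a non-empty Zariski open condition. A subgroup that spans a vector
space of characteristic zero is Zariski dense in it. Hence some $a\in\cA$ works
for all $i$. If this $a$ is a root of unity then $\delta_a=0$, so all the targets
vanish and we may take $a=\ell$ instead. The proposition is proved, apart from
the lemma.
\end{proof}

\begin{lem}\label{pairing}
Let $V$ be one of the $V_i$ above. Let $b\in\rH^1(U,V)$ be non-zero, and let $c$ be
a non-zero linear form on $\rH^2(U,V(1))$. Then $c(\delta_ab)\neq0$ for some
$a\in\cA$.
\end{lem}

\begin{proof}
Suppose not. By (B) and (C) we may regard $c$ as an element of
$\rH^1_c(U,V^*)=\rH^1_c(U',V^*)$ for every allowed $U'$. Its image $\bar c$ in
$\rH^1(U,V^*)$ is non-zero, by (B) and (b).

The class $b$ defines an extension of $E$ by $V$. Let
\[
0\to E\to W\to V^*\to0
\]
be the dual extension. Its connecting map $\rH^1_c(U',V^*)\to\rH^2_c(U',E)$ is, up
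to sign, the transpose of
\[
\cO(U')^\times\otimes E=\rH^1(U',E(1))\to\rH^2(U',V(1)),\qquad a\mapsto\delta_ab.
\]
Here the equality holds because the Picard group of $U'$ is finite. So $c$ lifts
to $\rH^1_c(U',W)$. The image of such a lift in $\rH^1(U,W)$ lifts $\bar c$ and
restricts to zero at each point of $U-U'$. The classes with these two properties
form a non-empty affine subspace of the finite dimensional space $\rH^1(U,W)$,
and this subspace decreases with $U'$. Hence there is a single lift $\tilde c$
of $\bar c$ that restricts to zero at every point of $\cP$.

A cocycle representing $\tilde c$ defines an affine action of $\pi_1(U)$ on $W$,
in which every Frobenius element at a point of $\cP$ has a fixed point. Let
$\mathbf G$ be the Zariski closure of the image of $\pi_1(U)$ in the affine group
of $W$. Its elements are block matrices
\[
g=\begin{pmatrix}1&\beta&z\\0&\rho&\xi\\0&0&1\end{pmatrix},
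\qquad \rho\in GL(V^*),\quad\beta\in V,\quad\xi\in V^*.
\]
Let $\Omega\subset\mathbf G$ be the open set where $\rho-1$ is invertible. An
element $g\in\Omega$ has exactly one fixed point in the quotient $V^*$ of $W$. On
the line above that point it acts as translation by
\[
\lambda(g)=z+\beta(1-\rho)^{-1}\xi .
\]
The regular function $\lambda$ vanishes at the Frobenius elements of $\cP$. By
\eqref{dense} it vanishes on all of $\Omega$.

The image of $\mathbf G$ in $GL(V^*)$ is reductive, because $V$ is irreducible,
and the kernel $\mathbf N$ is unipotent. Choose a Levi subgroup of $\mathbf G$, and
choose the splitting of our flag so that this subgroup is block diagonal. The
Lie algebra $\mathfrak n$ of $\mathbf N$ is then a subrepresentation of
$V\oplus V^*\oplus E$, the three summands corresponding to $\beta$, $\xi$ and $z$.
By (a) the Levi subgroup contains the scalars, and they act on these summands
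with distinct weights. So $\mathfrak n$ is the sum of its intersections with
them.

If $\mathfrak n\cap V=0$, then $\beta$ vanishes on $\mathbf G$ and $b=0$. If
$\mathfrak n\cap V^*=0$, then $\xi$ vanishes on $\mathbf G$ and $\bar c=0$. Neither
is the case, so $\mathfrak n$ contains $V$ and $V^*$ by irreducibility. It then
contains their bracket, which is the third summand. Thus $\mathbf G$ contains all
translations by elements of the line $E\subset W$. Composing $g\in\Omega$ with the
translation by $1$ adds $1$ to $\lambda(g)$. This is a contradiction, since
$\Omega$ is not empty.
\end{proof}

\section{Direct images from a point}

In this section $S$ is as in Theorem~3, and schemes are separated and of finite
type over $S$. The operations $\rR f_*$ and $\rR\mathbf{Hom}$ preserve $D$, by
Deligne's finiteness theorem \cite[Th.~finitude]{SGA}. For a point $x$ above
$s\in S$, put
\[
d(x)=\operatorname{tr.deg}(k(x)/k(s))+\dim\overline{\{s\}}.
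\]
This number drops under proper specialisation, and quasi-finite morphisms
preserve it.

\begin{notation}
We regard $D(X)$ as a stable $\infty$-category (see \cite{BS}, \cite{HRS}). For a
point $x\in X$, put $D(x)=\varinjlim D(U)$, where $U$ runs over the non-empty open
subsets of $\overline{\{x\}}$. Its heart $C(x)$ consists of the representations
of the Galois group of $k(x)$ that come from a lisse sheaf on some $U$.

Let $Z$ be a scheme or a point. The t-structure of $D(Z)$ extends to
$\Ind D(Z)$. Its heart $\Ind C(Z)$ is a Grothendieck category, so it has enough
injectives; we call these \emph{injectives on $Z$}. Morphisms of degree one
between objects of a heart are extensions. So $\Hom(F,I[1])=0$ whenever
$F\in\Ind C(Z)$ and $I$ is injective. In higher degrees nothing is clear in
advance.

For a morphism $f$ between schemes or points, the t-exact functor $f^*$ on the
ind-categories has a right adjoint $\rR f_*$ that commutes with direct limits.
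For schemes it extends the usual functor. For the inclusion $i_x:x\to X$ it is
given by
\[
\rR i_{x*}i_x^*M=\varinjlim\nolimits_U\rR j_{U*}j_U^*M,
\]
with $U$ as above and $j_U:U\to X$ the inclusion. In all cases $f_*=\rR^0f_*$
preserves injectives, because it has an exact left adjoint.
\end{notation}

The category $C(X)$ is Noetherian. Indeed, in an increasing chain of subsheaves
$F_n\subset F$ the generic stalks are constant from some $n_0$ on. The sheaves
$F_n/F_{n_0}$ then vanish on a dense open set on which $F/F_{n_0}$ is lisse, and
Noetherian induction applies. Consequently an object of $\Ind C(X)$ is the union
of its constructible subsheaves, and it is zero if all its stalks are zero.

The result we are after is the following.

\begin{prop}\label{local}
Let $x\in X$ and let $I$ be injective on $x$. Then $\rR^qi_{x*}I=0$ for all
$q>0$.
\end{prop}

\begin{proof}
We may assume that $X$ is integral with generic point $x$. We show that the
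stalk at each $\zeta\in X$ vanishes, by induction on $d(x)$ and, for fixed
$d(x)$, by descending induction on $d(\zeta)$. There is nothing to prove when
$\zeta=x$.

Let $B\subset S$ be the reduced closure of the image of $x$; it is $S$ or a closed
point. Then $X$ is flat over $B$, and its non-empty fibres are of one pure
dimension $m$. After shrinking $X$ around $\zeta$, there is a dominant
quasi-finite morphism $g:X\to\A^m_B$ (\cite[13.3.1]{EGA}). By Zariski's main
theorem we may enlarge $X$ so that $g$ is finite. Let $x'=g(x)$. The functor $g_*$
is exact, and $g_*\rR^qi_{x*}I=\rR^qi_{x'*}(g_*I)$, where $g_*I$ is injective on
$x'$. The stalk of this sheaf at $g(\zeta)$ contains the stalk we want. So we may
assume that $X=\A^m_B$.

\emph{Case 1: $\zeta$ is the generic point of its fibre over $B$.} As
$\zeta\neq x$, the local ring at $\zeta$ is a discrete valuation ring. The stalk
in question is $\rH^q(G_\zeta,I)$, where $G_\zeta$ is the inertia group. It
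vanishes for $q\geq2$, and for $q=1$ it is a twist of the coinvariants of $I$.
Form $\cL$ as in~\ref{kummer}, with $a$ a uniformiser. Being injective, $I$ is a
direct summand of $I\otimes\cL$. Some element of $G_\zeta$ acts on the Kummer
torsor as a non-trivial translation. So $I\otimes\cL$ has no coinvariants, by
Lemma~\ref{translate} below.

\emph{Case 2: $\zeta$ is not generic in its fibre.} The coordinates of $\zeta$ are
then algebraically dependent over the residue field of its image in $B$. Hence
$\zeta$ is closed in its fibre for one of the coordinate projections to
$Y=\A^{m-1}_B$. Replace $X$ by $\PP^1_Y$, and let $\pi:X\to Y$ be the projection.
Let $y$ be the generic point of $Y$, and let $P$ be the geometric fibre of $\pi$
through $\zeta$. Consider the triangle
\[
J\to\rR i_{x*}I\to Q,\qquad J=i_{x*}I,\quad Q=\tau_{\geq1}\rR i_{x*}I .
\]

By Proposition~\ref{generic} below, $\rR\pi_*\rR i_{x*}I=\rR i_{y*}I'$ with $I'$
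injective on $y$. Since $d(y)<d(x)$, this complex lies in degree zero. Proper base
change now gives injections
\[
\rH^q(P,Q)\hookrightarrow\rH^{q+1}(P,J)\qquad(q\geq1).
\]
The generic point $\theta$ of the fibre through $\zeta$ has $d(\theta)>d(\zeta)$,
so $Q$ vanishes at $\theta$ by the second induction. The cohomology sheaves of
$Q|P$ are therefore unions of sheaves with finite support. Thus $\rH^q(P,Q)$ is
the direct sum of the stalks of $\rR^qi_{x*}I$ at the closed points of $P$.

It remains to see that $\rH^{q+1}(P,J)=0$ for $q\geq1$, and as $P$ is a curve only
$\rH^2$ is in doubt. Form $\cL$ with $a$ the coordinate on $\mathbb G_{m,Y}$, and
let $j:\mathbb G_{m,Y}\to X$ be the inclusion. The sheaf $J$ is injective, so it
is a direct summand of $J\otimes j_*\cL$. On $P$, the $\rH^2$ of a sheaf is a twist
of the Galois coinvariants of its generic stalk. The inertia group at $0\in P$
translates the Kummer torsor non-trivially. Hence
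$\rH^2(P,J\otimes j_*\cL)=0$, again by Lemma~\ref{translate}.
\end{proof}

Here are the two statements that were used.

\begin{lem}\label{translate}
Let $\tau$ be an automorphism of a finite dimensional $E$-vector space $L$. Let it
act on $E[t]$ by $t\mapsto t+c$, where $c\neq0$. Then $\tau-1$ is surjective on
$L\otimes E[t]$.
\end{lem}

\begin{proof}
Write $L=L'\oplus L''$, with $\tau-1$ invertible on $L'$ and nilpotent on $L''$.
Filtering by degree, we see that $\tau-1$ is invertible on $L'\otimes E[t]$. On
$L''\otimes E[t]$ it has the same image as $\log\tau=N+c\,d/dt$, where $N$ is a
nilpotent endomorphism of $L''$. Conjugation by $\exp(tN/c)$ turns this operator
into $c\,d/dt$, which is surjective.
\end{proof}

\begin{prop}\label{generic}
Let a morphism of schemes take $x$ to $y$, and let $f:x\to y$ be the induced
morphism of points. If $I$ is injective on $x$, then $\rR f_*I$ is an injective on
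$y$, placed in degree zero.
\end{prop}

\begin{proof}
The assertion is stable under composition. It is clear when $k(x)/k(y)$ is
finite. So let $x$ be the generic point of the affine line over $y$.

The complex $\rR f_*I$ is a direct limit of complexes
$M=\rR\Gamma(U_{\bar y},L)\in D(y)$. Here $L$ runs over the subobjects of $I$ lying
in $C(x)$, and $U$ over the sufficiently small non-empty open subsets of
$\A^1_y$. Each $M$ has cohomology $M^0$, $M^1$ in degrees $0$ and $1$ only. We must
show that the map $u:M^1\to\rR^1f_*I$ is zero.

We have $\Hom(M^1,\rR f_*I[1])=\Hom(f^*M^1,I[1])=0$. So the connecting map
\[
\Hom(M^1,\rR^1f_*I)\to\Hom(M^1,f_*I[2])
\]
is injective. It sends $u$ to the composite of $\partial:M^1\to M^0[2]$ with the
map induced by $M^0\to f_*I$.

Restriction to a closed point of $U$ gives a morphism $M\to N$ with $N\in C(y)$.
The induced map $M^0\to N$ is a monomorphism, since $U_{\bar y}$ is connected and
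$L$ is lisse. It kills $\partial$, because it extends to $M$. As $f_*I$ is
injective, $M^0\to f_*I$ factors through $N$, and so it kills $\partial$ as well.
Hence $u=0$.
\end{proof}

\begin{remark}
Proposition~\ref{generic} is a form of the generic step in \cite[\S2.1]{Be} and
of \cite[Proposition~2.2]{No}.
\end{remark}

\section{Effaceability and derived categories}

\begin{lem}\label{embed}
Every $G\in C(X)$ embeds in a finite direct sum $J=\bigoplus i_{x*}I_x$, where
$I_x$ is injective on $x$.
\end{lem}

\begin{proof}
Partition $X$ into finitely many irreducible locally closed sets on which $G$ is
lisse. For the generic point $x$ of each, embed $i_x^*G$ in an injective $I_x$.
The kernel of the resulting map $G\to J$ vanishes at all these points. A subsheaf
of a lisse sheaf on an irreducible scheme is zero if its generic stalk is zero,
so the kernel is zero.
\end{proof}

Write $J$ as the union of its constructible subsheaves $G'\supset G$. Let $T$ be an
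additive functor with values in constructible sheaves or in finite dimensional
vector spaces. If $\varinjlim T(G')=0$, then $T(G)\to T(G')$ is zero for some
$G'$. So to prove that $T$ is effaceable, it is enough to show that its extension
to $\Ind C(X)$ vanishes on the objects $i_{x*}I$ with $I$ injective.

\begin{proof}[Proof of Theorem~3]
By Proposition~\ref{local} we have $i_{x*}I=\rR i_{x*}I$. Let $y=f(x)$.
Proposition~\ref{generic} gives $\rR f_*(i_{x*}I)=\rR i_{y*}I'$ with $I'$ injective
on $y$. By adjunction we also have
\[
\rR\mathbf{Hom}(F,i_{x*}I)=\rR i_{x*}\bigl((i_x^*F)^\vee\otimes I\bigr),
\]
and $(i_x^*F)^\vee\otimes I$ is injective, because tensoring with $i_x^*F$ is exact.
Both complexes lie in degree zero, by Proposition~\ref{local}.
\end{proof}

From now on $S=\Spec\Z[1/\ell]$, so that $d(x)=\dim\overline{\{x\}}$. The next
proposition is the only place where the first section is used.

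\begin{prop}\label{point}
Let $x$ be a point of an arithmetic scheme, let $L\in C(x)$, and let $I$ be
injective on $x$. Then $\Hom(L,I[q])=0$ for all $q>0$.
\end{prop}

\begin{proof}
Replacing $I$ by $L^\vee\otimes I$, we may assume that $L=E$. By
Proposition~\ref{generic} we may assume that $x$ is a point of $S$. The case $q=1$
holds by injectivity. This settles the closed points of $S$, since a finite
field has cohomological dimension one.

Now let $k(x)=\Q$. Let $g:x'\to x$ correspond to $K=\Q(\mu_{2\ell})$, and embed
$g^*I$ in an injective $I'$. Then $I\to g_*I'$ is a monomorphism, so it splits.
We may therefore assume that $k(x)=K$. The group $\Hom(E,I[q])$ is the direct
limit of the groups $\rH^q(U,V)$, where $V$ runs over the finite dimensional
subobjects of $I$ and $U$ over the open sets on which $V$ is lisse. By (A) only
$q=2$ remains.

Given $V$, choose $a$ as in Corollary~\ref{vanish} and shrink $U$ so that $a$ is a
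unit. As $I$ is injective, the inclusion $V\to I$ extends to
$V\otimes N_\infty\otimes\cL$. The $\rH^2$ of this ind-sheaf on $U$ is zero. So
$\rH^2(U,V)$ maps to zero in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~2]
The spaces $\Hom(F,G[q])$ are finite dimensional, being cohomology groups of a
constructible complex on $S$. By Propositions~\ref{local} and~\ref{point},
\[
\Hom(F,i_{x*}I[q])=\Hom(F,\rR i_{x*}I[q])=\Hom(i_x^*F,I[q])=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~1]
We use the criterion of \cite[Lemma~1.4]{Be} and \cite[3.1.16]{BBD}. The
realisation functor of a bounded t-structure is an equivalence if every morphism
$F\to G[q]$, with $F,G$ in the heart and $q>0$, is killed by a monomorphism
$G\to G'$ in the heart. For $C(X)$ this is Theorem~2.

For $\Perv(X)$ it is enough to prove:
\begin{quote}
$(*)$\quad $\Hom(F,P[q])=0$ for $q>0$, whenever $F\in\Perv(X)$ and $P$ is injective
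in $\Ind\Perv(X)$.
\end{quote}
The case $q=1$ holds by injectivity. For $q\geq2$ we follow Beilinson in reducing
to the generic points, by induction on $\dim X$.

Let $j:U\to X$ be a dense affine open subset, with complement $i:Z\to X$. The
functors $j_!$ and $\rR j_*$ are perverse t-exact, by Gabber's affine vanishing
theorem (\cite[Exp.~XV]{ILO}, \cite[\S2.2]{Mo}). Hence $i^*F$ lies in perverse
degrees $-1$ and $0$, while $i^!P$ has perverse cohomology $P^0$, $P^1$ in degrees
$0$ and $1$ only.

The object $P^0$ is injective in $\Ind\Perv(Z)$, because $i_*$ is exact. So it
satisfies $(*)$, by induction. For $M\in\Perv(Z)$, both ends of the exact
sequence
\[
\Hom(i_*M,P[1])\to\Hom(M,P^1)\to\Hom(M,P^0[2])
\]
therefore vanish. Thus $P^1=0$, and $\Hom(i^*F,i^!P[q])=0$ for $q\geq2$. It follows
that
\[
\Hom(F,P[q])\to\Hom(j^*F,j^*P[q])
\]
is injective for $q\geq2$. Letting $U$ shrink, we embed $\Hom(F,P[q])$ in the
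direct sum of the groups $\Hom(i_x^*F,i_x^*P[q])$, where $x$ runs over the generic
points of $X$.

At such a point, $i_x^*F[-d(x)]$ lies in $C(x)$ and $I=i_x^*P[-d(x)]$ lies in
$\Ind C(x)$. Let $L\in C(x)$. For every small enough affine open neighbourhood
$j:U\to X$ of $x$, the complex $j_!L[d(x)]$ is perverse, and so
\[
\Ext^1(L,I)=\varinjlim\nolimits_U\Hom\bigl(j_!L[d(x)],P[1]\bigr)=0 .
\]
By Baer's criterion $I$ is injective on $x$. Proposition~\ref{point} now gives
$(*)$.
\end{proof}

\begin{cor}
Let $X$ be a variety over a finitely generated field of characteristic different
from $\ell$. The category of horizontal $\ell$-adic complexes on $X$, in the sense
of \cite{Hu} and \cite[\S2.4]{Mo}, is the bounded derived category of horizontal
constructible sheaves, and also that of horizontal perverse sheaves.
\end{cor}

\begin{proof}
This category is the direct limit of the categories $D(\mathcal X)$ over the
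arithmetic models $\mathcal X$ of $X$. The transition functors may be taken to be
restrictions to open subsets, and these are t-exact for both t-structures. So
the criterion verified in the proof of Theorem~1 passes to the limit.
\end{proof}

\end{document}
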